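\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\cc{{\mathbb C}}
\def\AA{\mathfrak A}
\def\BB{\mathfrak B}
\def\CC{\mathfrak C}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\G{\mathcal G}
\def\H{\mathcal H}
\def\J{\mathcal J}
\def\K{\mathcal K}
\def\L{\mathcal L}
\def\M{\mathcal M}
\def\R{\mathcal R}
\def\S{\mathcal S}
\def\T{\mathcal T}
\def\eps{\varepsilon}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}
\title{On the Degree of Transitivity of Algebras Containing a von Neumann Subalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n$ we construct an algebra of Hilbert space operators which is $n$-fold transitive but not $(n+1)$-fold transitive. It is generated by one unitary operator and one projection. This gives negative answers to a question of Arveson and to a question of Radjavi and Rosenthal. We also construct a strongly dense algebra which contains a standard type $II_1$ factor and is not ultraweakly dense. For every von Neumann algebra $\M$, we then determine the possible degrees of transitivity of algebras which contain $\M'$ and are not ultraweakly dense. In particular, $2$-fold transitivity forces strong density for the algebras containing $\M'$ if and only if $\M$ has a nonzero finite direct summand.
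\end{abstract}

\section*{Introduction}

Let $\AA$ be a unital algebra of bounded operators on a complex Hilbert space $\H$. One calls $\AA$ \emph{$n$-fold transitive} if $\{(A\xi_1,\dots,A\xi_k):A\in\AA\}$ is dense in $\H\oplus\cdots\oplus\H$ whenever $k\le n$ and $\xi_1,\dots,\xi_k$ are linearly independent. For $n=1$ one says \emph{transitive}. Strong density in $\B(\H)$ amounts to $n$-fold transitivity for all $n$. In the purely algebraic setting, Jacobson's density theorem shows that the case $n=2$ implies all the others. Arveson asked whether this remains true on Hilbert space (\cite{Ar2}; see also 10.5 of~\cite{R-R}).

Positive results are known when $\AA$ contains a large von Neumann algebra. Transitivity alone gives strong density if $\AA$ contains a maximal abelian von Neumann algebra (Arveson~\cite{Ar}) or an abelian von Neumann algebra of finite multiplicity (Douglas and Pearcy~\cite{D-P}). In the first case it even gives ultraweak density~\cite{Ar3}. Fang, Hadwin and Ravichandran (Theorem 3.1 of~\cite{FHR}) answered Arveson's question affirmatively for algebras containing the commutant of a finite von Neumann algebra.

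Recent preprints show that transitivity alone does not suffice in general. OpenAI constructed a nonscalar operator with transitive commutant~\cite{O2} (see~\cite{M-T} for a shorter proof), and an operator in the hyperfinite type $II_1$ factor with no nontrivial invariant projection in that factor~\cite{O1}. Operators with no nontrivial invariant subspace appear in~\cite{Cl,Ba}, and infinite hyperfinite factors are treated in~\cite{Ch}. The transitive algebras obtained from these operators all commute with a nonscalar operator. Hence none of them is $2$-fold transitive, and they leave Arveson's question open.

In section 3 we answer that question in the negative, at every level: \emph{for each $n\ge1$ there is an $n$-fold transitive algebra which is not $(n+1)$-fold transitive.} The algebra is generated by a unitary operator and a projection. So a transitive algebra generated by normal operators need not be strongly dense. This answers a question of Radjavi and Rosenthal~\cite{R-R}, recalled in section 3 of~\cite{FHR}. In section 4 we show that the theorem of~\cite{FHR} fails for the ultraweak topology, already for the hyperfinite type $II_1$ factor in standard form.

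These examples lead to a complete form of the theorem of~\cite{FHR}. The \emph{degree} of a transitive algebra is the supremum of those $n$ for which it is $n$-fold transitive. Thus degree $\infty$ means strong density. For a von Neumann algebra $\M$, let $\Delta(\M)$ be the set of degrees of the transitive algebras which contain $\M'$ and are not ultraweakly dense. In section 5 we prove that
\[
\Delta(\M)=\begin{cases}
\emptyset&\text{if $\M$ has a nonzero finite type $I$ summand,}\\
\{1,2,3,\dots,\infty\}&\text{if $\M$ is properly infinite,}\\
\{1,\infty\}&\text{otherwise.}
\end{cases}
\]
In the last line, the presence of $1$ is deduced from~\cite{O1}, and the absence of $2,3,\dots$ comes from~\cite{FHR}. This is the only place where we use a result of the recent preprints. The first line is an ultraweak version of~\cite{D-P}. For finite $\M$ we also identify the strong closure of every transitive algebra containing $\M'$.

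The framework of section 3 is taken from~\cite{O2}. We work with vector-valued functions over the dyadic odometer, decompose invariant subspaces by means of multiplication operators, and link different fibers using two families of weights which drift in opposite directions. The fibers in~\cite{O2} carry weighted shifts, which are analyzed by Domar's theorem. A $2$-fold transitive algebra cannot commute with such a field of operators. We therefore build a subspace of a multiple of each fiber, by iterating two mutually dual finite dimensional operations. As in the tower constructions of~\cite{Cl,Ba}, each perturbation is small compared with the constants of the earlier stages.

Section 1 collects elementary facts, and section 2 contains the finite dimensional construction. Background on von Neumann algebras and direct integrals can be found in~\cite{K-R}.

\section{On $m$-dense algebras}

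Hilbert spaces are separable, subspaces are closed, and algebras contain the identity. The closed span of a set $D$ is written $[D]$. For $1\le m\le\infty$, let $\H^{(m)}=\H\otimes\ell^2_m$ be the direct sum of $m$ copies of $\H$. Put $T^{(m)}=T\otimes I$ and $\AA^{(m)}=\{T^{(m)}:T\in\AA\}$. The entries of a vector of $\H^{(m)}$ are its \emph{coordinates}. For $k<m$ we embed $\H^{(k)}$ in $\H^{(m)}$ by appending zeros. We write $\Lat$ for the lattice of invariant subspaces. The members of $\Lat\B(\H)^{(m)}$ are the subspaces $\H\otimes W$, and we call them \emph{trivial}.

We say that $\AA$ is \emph{$m$-dense} if $[\AA^{(m)}f]=[\B(\H)^{(m)}f]$ for all $f\in\H^{(m)}$. The next proposition is standard (compare Proposition 1.3 of~\cite{FHR}).

\begin{Proposition}\label{dense}
An algebra $\AA$ is $m$-dense if and only if every member of $\Lat\AA^{(m)}$ is trivial. For finite $m$ this is equivalent to $m$-fold transitivity. For $m=\infty$ it is equivalent to ultraweak density.
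\end{Proposition}
\begin{proof}
The first assertion holds because $[\AA^{(m)}f]$ is the smallest invariant subspace containing $f$. For the second, express the coordinates of $f$ in a basis of their span. The third follows from the Hahn--Banach theorem, since the ultraweakly continuous functionals are the maps $T\mapsto\langle T^{(\infty)}f,g\rangle$.
\end{proof}

For finite $m$, therefore, $m$-density depends only on the strong closure.

\begin{Lemma}\label{tensor}
Let $\G\ne0$ be a Hilbert space. The algebraic tensor product $\B(\G)\otimes\AA$ is $m$-dense if and only if $\AA$ is $m$-dense.
\end{Lemma}
\begin{proof}
The members of $\Lat(\B(\G)\otimes\AA)^{(m)}$ are exactly the subspaces $\G\otimes\L$ with $\L\in\Lat\AA^{(m)}$.
\end{proof}

\begin{Lemma}\label{corner}
Let $\AA$ be $n$-fold transitive and let $e\in\AA$ be a nonzero projection. Then $e\AA e$ is $n$-fold transitive on $e\H$. If $e\AA e$ is strongly (or ultraweakly) dense in $\B(e\H)$, then $\AA$ is dense in $\B(\H)$ in the same topology.
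\end{Lemma}
\begin{proof}
The first assertion is clear. In the second, the closure of $\AA$ is a norm closed algebra containing a rank one operator $\langle\cdot,\eta\rangle\xi$. It then contains $\langle\cdot,B^*\eta\rangle A\xi$ for all $A,B\in\AA$. Since $\AA$ and $\AA^*$ are transitive, it contains all operators of finite rank.
\end{proof}

Let $\Omega$ be a probability space and $F$ a Hilbert space. Recall that a subspace of $L^2(\Omega;F)$ invariant under $L^\infty(\Omega)$ has the form $\{f:f(x)\in L_x\text{ a.e.}\}$. We call the subspaces $L_x\subseteq F$ its \emph{fibers}. The projections $\Pi(x)$ onto $L_x$ depend measurably on $x$, and intersections of two such subspaces are computed fiberwise.

\section{From one finite dimensional stage to the next}

Let $F,G$ be finite dimensional Hilbert spaces and let $n$ be a positive integer. For subspaces $K\subseteq F^{(n)}$ and $L\subseteq G^{(n)}$ put
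\[
\Hom(K,L)=\{A\in\B(F,G):A^{(n)}K\subseteq L\}.
\]
Then $A\in\Hom(K,L)$ if and only if $A^*\in\Hom(L^\perp,K^\perp)$. We call $K$ \emph{free} if it has a basis $\kappa^1,\dots,\kappa^p$ whose $np$ coordinates $\kappa^a_i$ are linearly independent in $F$. The zero subspace is free.

The first lemma uses the familiar duality between $k$-fold transitivity and annihilators of rank at most $k$ (see~\cite{Az,DMR}).

\begin{Lemma}\label{free}
Suppose that $K$ and $L^\perp$ are free and $k<n$. If $\xi\in F^{(k)}$ has linearly independent coordinates, then $\{A^{(k)}\xi:A\in\Hom(K,L)\}=G^{(k)}$.
\end{Lemma}
\begin{proof}
Otherwise there is $0\neq\zeta\in G^{(k)}$ such that $A\mapsto\sum_j\langle A\xi_j,\zeta_j\rangle$ vanishes on $\Hom(K,L)$. Choose bases $(\kappa^a)$ of $K$ and $(\lambda^b)$ of $L^\perp$ as in the definition of freeness. The space $\Hom(K,L)$ is the common kernel of the functionals $A\mapsto\sum_i\langle A\kappa^a_i,\lambda^b_i\rangle$. Hence there is a scalar matrix $c=(c_{ab})$ with
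\[
\sum_{j=1}^k\xi_j\otimes\overline{\zeta_j}=\sum_{i=1}^n\sum_{a,b}c_{ab}\,\kappa_i^a\otimes\overline{\lambda_i^b}\qquad\text{in }F\otimes\overline G.
\]
The left side is a nonzero tensor of rank at most $k$. By freeness the right side has rank $n\cdot\operatorname{rank}c$. This is impossible, as $k<n$.
\end{proof}

Either $K$ or $K^\perp$ can be made free by a small perturbation in a larger space. Let $J_i:K\to K^{(n)}$ be the inclusion as the $i$th summand. For $\delta>0$ define
\begin{align*}
K^-_\delta&=\{(\kappa_i\oplus\delta J_i\kappa)_{i=1}^n:\kappa\in K\}\subseteq(F\oplus K^{(n)})^{(n)},\\
K^+_\delta&=\big((K^\perp)^-_\delta\big)^\perp\subseteq\big(F\oplus(K^\perp)^{(n)}\big)^{(n)}.
\end{align*}

\begin{Lemma}\label{ops}
These operations have the following properties.
\begin{enumerate}
\item $K_\delta^-$ and $(K_\delta^+)^\perp$ are free.
\item For either sign, each unit vector of $K$ is within $\delta\sqrt n$ of $K^\pm_\delta$, and each unit vector of $K^\perp$ is within $\delta\sqrt n$ of $(K^\pm_\delta)^\perp$.
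\item For $\alpha,\beta>0$ there are linear maps $A\mapsto A^\pm$ on $\Hom(K,L)$ such that
\[
A\oplus A^\pm\in\Hom(K_\alpha^\pm,L_\beta^\pm),\qquad
\|A^-\|\le\frac\beta\alpha\|A\|,\qquad\|A^+\|\le\frac\alpha\beta\|A\|.
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Consider the sign $-$. If $(\kappa^a)$ is a basis of $K$, the vectors $J_i\kappa^a$ are linearly independent. This gives 1. For 2, note that $(\delta J_i\kappa)_i$ has norm $\delta\sqrt n\|\kappa\|$ and that $K^\perp\subseteq(K^-_\delta)^\perp$. For 3, let $A_0:K\to L$ be the restriction of $A^{(n)}$ and put $A^-=(\beta/\alpha)A_0^{(n)}$. Then
\[
(A\oplus A^-)(\kappa_i\oplus\alpha J_i\kappa)=(A_0\kappa)_i\oplus\beta J_iA_0\kappa,
\]
as required. For the sign $+$, assertions 1 and 2 follow by taking orthogonal complements. For 3, apply the case just proved to $A^*\in\Hom(L^\perp,K^\perp)$, with $\alpha$ and $\beta$ interchanged, and take adjoints.
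\end{proof}

Now fix $m$ with $2\le m\le\infty$, and put $m_s=\min(m,s+2)$ for $s\ge0$. Let $E=\ell^2$, with basis $e_1,e_2,\dots$. We shall choose spaces $E_0\subsetneq E_1\subsetneq\cdots$, each spanned by a finite initial segment of this basis, and subspaces
\[
K_{s,u}\subseteq E_s^{(m_s)}\qquad(0\le u<2^s).
\]
We start with $E_0=[e_1,e_2]$ and $K_{0,0}=\cc(e_1,0)$. Let $P_s$ be the projection onto $E_s$. Operators on $E_s$ are extended by zero to $E$, and $K_{s,u}^\perp$ is the complement in $E_s^{(m_s)}$. Put $\S_s(u,v)=\Hom(K_{s,u},K_{s,v})$. In passing from stage $s$ to stage $s+1$, we write $u^0=u$ and $u^1=u+2^s$. Finally, let
\[
\Gamma_{s,k}=\Big\{\xi\in E^{(k)}:\|\xi\|\le1,\ \Big\|\sum_jc_jP_s\xi_j\Big\|\ge2^{-s}\|c\|\text{ for all }c\in\cc^k\Big\}.
\]

\begin{Proposition}\label{tower}
One can choose $E_s$, $K_{s,u}$ and positive numbers $1>\eps_0\ge\eps_1\ge\cdots$ tending to $0$ so that the following hold for all $s\geq0$, $0\le u,v<2^s$ and $i\in\{0,1\}$.
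\begin{enumerate}
\item[(a)] Each unit vector of $K_{s,u}$ is within $2^{-s-4}$ of $K_{s+1,u^i}$, and each unit vector of $K_{s,u}^\perp$ is within $2^{-s-4}$ of $K_{s+1,u^i}^\perp$.
\item[(b)] If $u<v$, there is a linear map $A\mapsto A\oplus A'$ from $\S_s(u,v)$ into $\S_{s+1}(u^i,v^i)$, where $A'$ acts on $E_{s+1}\ominus E_s$ and $\|A'\|\le\eps_s\|A\|$.
\item[(c)] If $u<v$ and $A\in\S_s(u,v)$ is a contraction, there is a contraction $B\in\S_{s+1}(u^i,v^i)$ such that $P_sBP_s=A$ and both $B$ and $B^*$ are isometric on $E_s$.
\item[(d)] If $1\le k<m_s$, $\xi\in\Gamma_{s,k}$, $\eta\in E_s^{(k)}$ and $\|\eta\|\le1$, there is $A\in\S_{s+1}(u^0,v^1)$ with $A^{(k)}\xi=\eta$ and $\eps_{s+1}\|A\|\le2^{-s}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Put $\eps_0=2^{-5}$. Suppose that stage $s$ has been constructed and that $\eps_s\sqrt{m_s}\le2^{-s-4}$. Using the operations above with $n=m_s$, put
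\[
N_{u^0}=(K_{s,u})^-_{\eps_s^{u+1}},\qquad N_{u^1}=(K_{s,u})^+_{\eps_s^{2^s-u}}.
\]
Thus for each $w<2^{s+1}$ we have $N_w\subseteq F_w^{(m_s)}$, where $F_w$ is a finite dimensional space containing $E_s$. Let $d=\max_w\dim F_w$ and $E_{s+1}=[e_1,\dots,e_{3d}]$. For each $w$, embed $F_w$ isometrically in $E_{s+1}$, fixing $E_s$ pointwise. Write $E_{s+1}=F_w\oplus Y_w\oplus Z_w$ with $\dim Y_w\ge d$ and $\dim Z_w\ge d$. Define
\[
K_{s+1,w}=N_w\oplus Y_w^{(m_s)}\oplus0\subseteq E_{s+1}^{(m_s)}\subseteq E_{s+1}^{(m_{s+1})}.
\]
Every member of $\Hom(N_w,N_{w'})$, extended by zero, belongs to $\S_{s+1}(w,w')$. Hence (a) and (b) follow from Lemma~\ref{ops}. In (b) the relevant ratio of parameters is $\eps_s^{v-u}\le\eps_s$ for both values of $i$.

For (c), let $C=A\oplus A^\pm\in\Hom(N_{u^i},N_{v^i})$ be the contraction used in (b). Its Halmos dilation~\cite{Ha}
\[
\begin{pmatrix}C&(I-CC^*)^{1/2}\\(I-C^*C)^{1/2}&-C^*\end{pmatrix}:F_{u^i}\oplus F_{v^i}\longrightarrow F_{v^i}\oplus F_{u^i}
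\]
is unitary. Identify the second summand of the domain with a subspace of $Z_{u^i}$, and the second summand of the range with a subspace of $Y_{v^i}$. Extending by zero, we obtain a partial isometry $B$ on $E_{s+1}$. Its initial and final spaces contain $E_s$, and $P_sBP_s=A$. It vanishes on $Y_{u^i}$, and $B^{(m_s)}$ maps $N_{u^i}$ into $N_{v^i}\oplus Y_{v^i}^{(m_s)}$. So $B\in\S_{s+1}(u^i,v^i)$.

For (d), let $\xi'$ be the projection of $\xi$ onto $F_{u^0}^{(k)}$. It belongs to the compact set $\Gamma_{s,k}\cap F_{u^0}^{(k)}$, all of whose members have independent coordinates. The spaces $N_{u^0}$ and $N_{v^1}^\perp$ are free. By Lemma~\ref{free}, the linear map
\[
\Phi_{\xi'}:\Hom(N_{u^0},N_{v^1})\to F_{v^1}^{(k)},\qquad A\mapsto A^{(k)}\xi',
\]
is onto for each $\xi'$ in this compact set. The right inverses $\Phi_{\xi'}^*(\Phi_{\xi'}\Phi_{\xi'}^*)^{-1}$, formed with the Hilbert--Schmidt inner product, are continuous in $\xi'$ and hence uniformly bounded. There are only finitely many triples $u,v,k$. So there is a constant $C_s$, depending only on $s$, such that $A^{(k)}\xi'=\eta$ has a solution with $\|A\|\le C_s$. After extension by zero, $A^{(k)}\xi=\eta$. It remains to choose $0<\eps_{s+1}\le\eps_s$ with $\eps_{s+1}C_s\le2^{-s}$ and $\eps_{s+1}\sqrt{m_{s+1}}\le2^{-s-5}$.
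\end{proof}

\section{On transitive algebras of prescribed degree}

\begin{Theorem}\label{main}
Let $2\le m\le\infty$. There are a unitary operator $U$ and a projection $Q$ on $\ell^2$ such that the algebra of polynomials in $U$ and $Q$ is $k$-dense for every finite $k<m$, and is not $m$-dense.
\end{Theorem}

\begin{Corollary}
For each positive integer $n$ there is an algebra, generated by two normal operators, which is $n$-fold transitive but not $(n+1)$-fold transitive. In particular, a $2$-fold transitive algebra need not be strongly dense.
\end{Corollary}

We keep the objects of Proposition~\ref{tower}. Let $X$ be the space of sequences $x=(x_0,x_1,\dots)$ of zeros and ones, with the fair product measure. Put $[x]_s=\sum_{j<s}x_j2^j$. When $s$ is understood, we write $x=(u,z)$, where $u=[x]_s$ and $z=(x_s,x_{s+1},\dots)\in X$. Let $\H=L^2(X;E)$, and let $\chi_{s,u}\in L^\infty(X)$ be the indicator of $\{x:[x]_s=u\}$. Define
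\begin{align*}
\K_s&=\{f\in\H^{(m)}:f(x)\in K_{s,[x]_s}\text{ a.e.}\},\\
\K&=\{f\in\H^{(m)}:\dist(f,\K_s)\to0\text{ as }s\to\infty\},\\
\BB&=\{T\in\B(\H):T^{(m)}\K\subseteq\K\}.
\end{align*}
Then $\K$ is a closed subspace, and $\BB$ is an algebra closed under bounded strong limits.

\begin{Lemma}\label{nontrivial}
The subspace $\K$ is not trivial.
\end{Lemma}
\begin{proof}
Let $f_0$ and $g_0$ be the constant functions $(e_1,0)$ and $(e_2,0)$. Let $f_{s+1}(x)$ be the projection of $f_s(x)$ onto $K_{s+1,[x]_{s+1}}$, and let $g_{s+1}(x)$ be the projection of $g_s(x)$ onto $K^\perp_{s+1,[x]_{s+1}}$. These functions have norm at most $1$, and $f_s\in\K_s$, $g_s\perp\K_s$. By (a) they converge to functions $f,g$ with $\|f-f_0\|\le1/8$ and $\|g-g_0\|\le1/8$. Then $f\in\K$ and $g\perp\K$. Let $T$ act in each fiber as $\langle\cdot,e_1\rangle e_2$. Since $\langle T^{(m)}f_0,g_0\rangle=1$, we have $|\langle T^{(m)}f,g\rangle|\ge3/4$. So $\K$ is not invariant under $T^{(m)}$.
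\end{proof}

We next produce elements of $\BB$. Suppose that a bounded sequence $T_t$ converges strongly to $T$, and that $T_t^{(m)}\K_t\subseteq\K_t$ for all large $t$. Then $T\in\BB$. Indeed, if $f_t\in\K_t$ and $f_t\to f$, then $T_t^{(m)}f_t\to T^{(m)}f$. In particular $L^\infty(X)\subseteq\BB$.

Let $u<v<2^s$. For a bounded measurable field $a:X\to\B(E)$, define $T_{s,u,v}(a)\in\B(\H)$ by
\[
(T_{s,u,v}(a)f)(v,z)=a(z)f(u,z),\qquad(T_{s,u,v}(a)f)(w,z)=0\quad(w\ne v).
\]
Call $a$ \emph{admissible} if it is the pointwise strong limit of a uniformly bounded sequence of measurable fields $a_t$ such that, for all large $t$ and all $z$,
\[
a_t(z)\in\S_t\big([(u,z)]_t,[(v,z)]_t\big).
\]
By the preceding paragraph and dominated convergence, $T_{s,u,v}(a)\in\BB$ for every admissible $a$.

For $t\ge s$ we have $[(v,z)]_t-[(u,z)]_t=v-u>0$. So, starting from $A\in\S_s(u,v)$, we may apply (b) repeatedly, with $i=z_0,z_1,\dots$. This gives operators $A_t(z)\in\S_t([(u,z)]_t,[(v,z)]_t)$ of norm $\|A\|$. Each depends on finitely many digits of $z$, and $A_{t+1}(z)$ is obtained from $A_t(z)$ by adding a diagonal block of norm at most $\eps_t\|A\|$. They converge in norm to an admissible field $\widehat A(z)$, which is linear in $A$ and satisfies
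\begin{equation}\label{close}
\|\widehat A(z)-A\|\le\eps_s\|A\|.
\end{equation}
Let $\CC\subseteq\BB$ be the algebra generated by $L^\infty(X)$ and all the operators $T_{s,u,v}(\widehat A)$.

\begin{Lemma}\label{trans}
$\CC$ is $k$-dense for every finite $k<m$.
\end{Lemma}
\begin{proof}
Let $\L\in\Lat\CC^{(k)}$, with fibers $L_x\subseteq E^{(k)}$ and projections $\Pi(x)$. For almost every $z$,
\begin{equation}\label{inv}
\widehat A(z)^{(k)}L_{(u,z)}\subseteq L_{(v,z)}\qquad(s\ge1,\ u<v<2^s,\ A\in\S_s(u,v)).
\end{equation}
One null set suffices, because $\widehat A$ is linear in $A$ and each $\S_s(u,v)$ is finite dimensional.

Let $\sigma_s:X\to X$ change the digit $x_s$. For each $h\in\H^{(k)}$ we have $h\circ\sigma_s\to h$ in norm, since this holds for functions of finitely many digits. Apply this to $h(y)=\Pi(y)e$, with $e$ running through a basis of $E^{(k)}$. A diagonal argument gives $s_1<s_2<\cdots$ such that
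\begin{equation}\label{rec}
\Pi(\sigma_{s_j}y)\to\Pi(y)\text{ strongly, for almost every }y.
\end{equation}

Fix $r$, a contraction $D$ on $E_r$, and a product $\theta$ (possibly empty) of some of $\sigma_0,\dots,\sigma_{r-1}$. We claim that
\begin{equation}\label{claim}
D^{(k)}L_x\subseteq L_{\theta x}\quad\text{for almost every }x.
\end{equation}
For almost every $x$, all tails $z$ of $x$ satisfy \eqref{inv}, the point $y=\theta x$ satisfies \eqref{rec}, and $x_{s_j}=0$ for infinitely many $j$. Fix such an $x$ and let $0\neq\xi\in L_x$. Choose a basis $\zeta=(\zeta_1,\dots,\zeta_l)$ of the span of the coordinates of $\xi$, with $\|\zeta\|\le1$. For all large $s$ we have $s\ge r$, $l\le k<m_s$ and $\zeta\in\Gamma_{s,l}$.

Suppose that $s$ is this large and $x_s=0$. At stage $s+1$ we can write $x=(u^0,z)$ and $\sigma_s\theta x=(v^1,z)$, with the same tail $z$. By (d) there is $A\in\S_{s+1}(u^0,v^1)$ with $A^{(l)}\zeta=D^{(l)}\zeta$ and $\eps_{s+1}\|A\|\le2^{-s}$. Then $A^{(k)}\xi=D^{(k)}\xi$. Since $u^0<v^1$, we may use \eqref{close} and \eqref{inv} at stage $s+1$ to get
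\[
\|(I-\Pi(\sigma_s\theta x))D^{(k)}\xi\|\le\|A^{(k)}\xi-\widehat A(z)^{(k)}\xi\|\le2^{-s}\|\xi\|.
\]
Let $s\to\infty$ through those $s_j$ with $x_{s_j}=0$. By \eqref{rec}, $D^{(k)}\xi\in L_{\theta x}$. This proves \eqref{claim}.

Thus $\L$ is invariant under $T^{(k)}$ whenever $T\in L^\infty(X)$ or $(Tf)(x)=Df(\theta x)$, with $r,D,\theta$ as above. These operators $T$ form a self-adjoint family. An operator commuting with all of them is multiplication by a scalar function which is invariant under every $\sigma_s$. By the zero-one law such a function is constant. So the family generates $\B(\H)$ as a von Neumann algebra, and $\L$ is trivial.
\end{proof}

Lemmas~\ref{nontrivial} and~\ref{trans} already answer Arveson's question. The rest of this section concerns the generators.

\begin{Lemma}\label{unitary}
$\CC$ is contained in the strongly closed linear span of the unitary operators in $\BB$.
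\end{Lemma}
\begin{proof}
This span is a weakly closed algebra containing $L^\infty(X)$. So it is enough to treat $T_{s,u,v}(\widehat A)$ with $\|A\|\le1$.

Fix $t\ge s$. Starting from $B_t(z)=A_t(z)$, apply (c) repeatedly. We obtain contractions $B_r(z)\in\S_r([(u,z)]_r,[(v,z)]_r)$ for $r\ge t$, each depending on finitely many digits of $z$. Let $\xi\in E_r$ and $q>r\geq t$. The vector $P_{r+1}B_q(z)\xi=B_{r+1}(z)\xi$ has norm $\|\xi\|$, and so $B_q(z)\xi=B_{r+1}(z)\xi$. Hence $B_q(z)$ converges strongly to an isometry $a^t(z)$. The same argument applies to the adjoints, so $a^t(z)$ is unitary. The field $a^t$ is admissible, and $P_ta^t(z)P_t=A_t(z)$.

It follows that $V_t=T_{s,u,v}(a^t)$ is a partial isometry in $\BB$, with initial projection $\chi_{s,u}$ and final projection $\chi_{s,v}$. As $t\to\infty$, $a^t(z)\to\widehat A(z)$ weakly for each $z$, and hence $V_t\to T_{s,u,v}(\widehat A)$ weakly.

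Applying this construction to $A=0$, we obtain for each $r\ge0$ a partial isometry in $\BB$ from $\chi_{r+1,2^r-1}$ to $\chi_{r+1,2^r}$. Each of these two families of projections has sum $I$. So the sum of the partial isometries is a unitary operator $S\in\BB$. It carries the fiber over $x$ to the fiber over $x+1$ (addition with carry), so that $S\chi_{s,w}S^*=\chi_{s,w+1}$ for $w<2^s-1$. Therefore $V_t\pm S^{v-u}(I-\chi_{s,u})$ are unitary operators in $\BB$, and $V_t$ is their average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $U_1,U_2,\dots$ be a strongly dense sequence in the set of unitary operators belonging to $\BB$. Choose distinct numbers $\lambda_1,\lambda_2,\dots$ of modulus one, none of which is an eigenvalue of any $U_i$. Put $\G=\ell^2\oplus\ell^2$. Let $p$ be the projection of $\ell^2$ onto the span of a vector with no zero entry, let $b=I+p$, and let
\[
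q=\begin{pmatrix}(I+b^2)^{-1}&b(I+b^2)^{-1}\\b(I+b^2)^{-1}&b^2(I+b^2)^{-1}\end{pmatrix}
\]
be the projection of $\G$ onto the graph of $b$. On $\G\otimes\H$ define
\[
U=\diag(\lambda_1I,\lambda_2I,\dots)\oplus\diag(U_1,U_2,\dots),\qquad Q=q\otimes I.
\]
Let $\AA$ be the algebra generated by $U$ and $Q$. Then $\G\otimes\K\in\Lat\AA^{(m)}$. By Lemma~\ref{nontrivial}, $\AA$ is not $m$-dense.

Let $\overline\AA$ be the strong closure of $\AA$, and let $p_j$ be the $j$th coordinate projection of $\ell^2$. By the mean ergodic theorem, $\overline\AA$ contains the projection onto $\ker(U-\lambda_jI)$, which is $(p_j\oplus0)\otimes I$. So $\overline\AA$ contains the von Neumann algebra generated by these projections and $Q$. Now the von Neumann algebra generated by $q$ and the $p_j\oplus0$ contains the four corners of $q$. The first corner gives $p\oplus0$, hence every $p_ipp_j\oplus0$, hence $\B(\ell^2)\oplus0$. The off-diagonal entries of $q$ are invertible, so we obtain all of $\B(\G)$.

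Thus $\B(\G)\otimes I\subseteq\overline\AA$. Multiplying $U$ by matrix units and summing, we get $I\otimes U_j\in\overline\AA$ for every $j$. By Lemma~\ref{unitary}, $\B(\G)\otimes\CC\subseteq\overline\AA$. By Lemmas~\ref{trans} and~\ref{tensor}, $\AA$ is $k$-dense for every finite $k<m$.
\end{proof}

\section{Strongly dense algebras related to the hyperfinite type $II_1$ factor}

For $m=\infty$, Theorem~\ref{main} separates strong density from ultraweak density. A different construction does this in the setting of~\cite{FHR}.

\begin{Theorem}\label{hyper}
Let $\R\subseteq\B(\H)$ be a hyperfinite factor of type $II_1$. There is a subalgebra $\T\subseteq\R$ such that the algebra $\AA$ generated by $\T$ and $\R'$ is strongly dense, but not ultraweakly dense, in $\B(\H)$.
\end{Theorem}

Write $\R$ as the tracial tensor product of the algebras $\R_s=M_2(\cc)\otimes M_{4^s}(\cc)$, $s\ge1$. Subscripts $<s$ and $>s$ denote tensor products over the corresponding indices. With $e_{ij}$ the matrix units of $M_2(\cc)$, define elements of $\R_s$ by
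\[
d_s=e_{11}\otimes I,\qquad v_s=e_{21}\otimes\diag(1,4^{-s},\dots,4^{-s}).
\]
Then $v_s=(I-d_s)v_sd_s$, and $v_s$ is injective on the range of $d_s$. Also $\|v_s\|=1$ and $\tau(|v_s|)\le4^{-s}$, where $\tau$ is the normalized trace.

Let $\D$ be the algebra generated by all the $d_s$, and let $\J_s$ be the linear span of $\R_{<s}v_s\D$. Then $\J_s\J_s=0$. Moreover, $\J_s$ is stable under multiplication on either side by $\D$ and by $\R_{<s}$, and hence by $\J_r$ for $r<s$. So $\T=\D+\sum_s\J_s$ is an algebra, and $\J=\sum_s\J_s$ is an ideal of $\T$.

\begin{Lemma}\label{finitek}
Let $k$ be finite. A projection $p\in\R\otimes M_k(\cc)$ whose range is invariant under $\T\otimes I$ belongs to $I\otimes M_k(\cc)$.
\end{Lemma}
\begin{proof}
We identify $\R$ with $\R\otimes I$, and write $\tau$ also for the normalized trace of $\R\otimes M_k(\cc)$. The elements $I-2d_s$ are orthonormal in $L^2(\tau)$. Hence $\tau(cd_s)\to\tau(c)/2$ for every $c$.

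The projection $p$ commutes with each $d_s$. Let $q_s$ be the supremum of the projections $wpd_sw^*$ over all unitary $w\in\R_{<s}$. Then $pd_s\le q_s\le d_s$, and $q_s$ commutes with $\R_{<s}$. Since $v_sw\in\T$ for each such $w$, the range projection of $v_sq_s$ is at most $p(I-d_s)$. This range projection is equivalent to $q_s$, because $v_s$ is injective on the range of $d_s$. Therefore
\[
\|q_s-pd_s\|_2^2=\tau(q_s)-\tau(pd_s)\le\tau(p(I-2d_s))\to0.
\]
Let $a\in\R_{<r}$ and $c=ap-pa$. For $s\ge r$, $cd_s$ is the commutator of $a$ and $pd_s-q_s$, so $\|cd_s\|_2\to0$. But $\|cd_s\|_2^2=\tau(c^*cd_s)\to\|c\|_2^2/2$. Hence $c=0$, and $p$ commutes with $\R$.
\end{proof}

\begin{Lemma}\label{notultra}
If $\H=L^2(\R,\tau)$, then $\AA$ is not ultraweakly dense.
\end{Lemma}
\begin{proof}
Here $\H$ is the tensor product of the finite dimensional spaces $\H_s=L^2(\R_s)$ along their trace vectors. Let $\phi_s$ and $\phi_{>s}$ be the corresponding vector states on $\B(\H_s)$ and $\B(\H_{>s})$. We have $\B(\H_s)=\R_s\otimes\R_s'$, where $\R_s'$ consists of the right multiplications. So for $y\in\R_s'$,
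\[
|\phi_s(v_sy)|\le\tau(|v_s|)\|y\|\le4^{-s}\|y\|=4^{-s}\|v_sy\|.
\]
By the Hahn--Banach theorem there is a functional $\psi_s$ on $\B(\H_s)$ which agrees with $\phi_s$ on $v_s\R_s'$ and has norm at most $4^{-s}$. For $t\ge0$ consider the normal functional
\[
\omega_t=(\phi_1-\psi_1)\otimes\cdots\otimes(\phi_t-\psi_t)\otimes\phi_{>t}
\]
on $\B(\H)$. Then $\omega_0$ is a state, and
\[
\sum_{t\ge1}\|\omega_t-\omega_{t-1}\|\le\sum_{t\ge1}4^{-t}\prod_{s<t}(1+4^{-s})\le e^{1/3}-1<1.
\]
So $\omega_t$ converges in norm to a nonzero normal functional $\omega$. For $t\ge s$, $\omega_t$ vanishes on $\B(\H_{<s})\otimes v_s\R_s'\otimes\B(\H_{>s})$, which contains $\J_s\R'$. Thus $\omega$ vanishes on the span of $\J\R'$, a nonzero ideal of $\AA$. If $\AA$ were ultraweakly dense, the ultraweak closure of this ideal would be a nonzero ultraweakly closed ideal of $\B(\H)$. It would then equal $\B(\H)$, contrary to $\omega\ne0$.
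\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyper}]
For $1\le m\le\infty$, the members of $\Lat\AA^{(m)}$ are the ranges of the projections $p\in\R\,\overline\otimes\,\B(\ell^2_m)$ with $(I-p)(\T\otimes I)p=0$. The trivial ones correspond to $p\in I\otimes\B(\ell^2_m)$. By Proposition~\ref{dense}, whether $\AA$ is $m$-dense therefore does not depend on the normal representation of $\R$. Now apply Lemmas~\ref{finitek} and~\ref{notultra}.
\end{proof}

\section{On transitive algebras containing the commutant of a von Neumann algebra}

\begin{Theorem}\label{class}
Let $\M$ be a von Neumann algebra on $\H\ne0$, and let $\Delta(\M)$ be the set of degrees of the transitive algebras which contain $\M'$ and are not ultraweakly dense in $\B(\H)$.
\begin{enumerate}
\item If $\M$ has a nonzero finite type $I$ summand, then $\Delta(\M)=\emptyset$.
\item If $\M$ has no such summand, but has a nonzero type $II_1$ summand, then $\Delta(\M)=\{1,\infty\}$.
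\item If $\M$ is properly infinite, then $\Delta(\M)=\{1,2,3,\dots,\infty\}$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}
For a von Neumann algebra $\M$, each of the following statements implies the others:
\begin{enumerate}
\item $\M$ has a nonzero finite direct summand;
\item every $2$-fold transitive algebra containing $\M'$ is strongly dense;
\item for some $n$, every $n$-fold transitive algebra containing $\M'$ is strongly dense.
\end{enumerate}
\end{Corollary}

We first prove the density statements that we need.

\subsection{The case of a finite von Neumann algebra}

The next proposition extends the dimension count of~\cite{FHR} to algebras which need not be $2$-fold transitive. A closed operator $S$ \emph{commutes} with a bounded operator $B$ if $BS\subseteq SB$.

\begin{Proposition}\label{bicomm}
Let $\M$ be finite and let $\AA\supseteq\M'$ be transitive. An operator $B\in\B(\H)$ lies in the strong closure of $\AA$ if and only if it commutes with every closed densely defined operator that commutes with $\AA$.
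\end{Proposition}
\begin{proof}
By transitivity, $\Lat\AA^{(2)}$ consists of $0$, $0\oplus\H$, $\H^{(2)}$, and the graphs of the closed densely defined operators commuting with $\AA$. So the condition on $B$ says that $\Lat\AA^{(2)}\subseteq\Lat B^{(2)}$, and it is necessary. Assume that it holds. It suffices to show that each nonzero $\L\in\Lat\AA^{(k)}$, with $k$ finite, is invariant under $B^{(k)}$.

The projection onto $\L$ lies in the finite von Neumann algebra $M_k(\M)$. Let $\dim\L$ be its center-valued trace, normalized so that one copy of $\H$ has dimension $1$. For a set $J$ of indices, let $\pi_J$ be the corresponding coordinate projection. If $\pi_J$ is injective on $\L$, polar decomposition gives $\dim[\pi_J\L]=\dim\L$.

Suppose first that a single coordinate projection $\pi_j$ is injective on $\L$. Then $[\pi_j\L]=\H$ and $\dim\L=1$. For $i\ne j$, the space $\L_i=[(\xi_j,\xi_i):\xi\in\L]$ belongs to $\Lat\AA^{(2)}$, has dimension $1$, and is not $0\oplus\H$. So it is a graph. Put
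\[
\L'=\{\xi\in\H^{(k)}:(\xi_j,\xi_i)\in\L_i\text{ for all }i\ne j\}.
\]
This subspace contains $\L$ and is invariant under $\AA^{(k)}$ and $B^{(k)}$. Since $\pi_j$ is injective on it, $\dim\L'=1$. Hence $\L=\L'$.

In general, choose a minimal set $J$ such that $\pi_J$ is injective on $\L$. For $j\in J$, the invariant subspace $\L^j=\L\cap\ker\pi_{J\setminus\{j\}}$ is nonzero, and $\pi_j$ is injective on it. By the first case, $\L''=\bigvee_{j\in J}\L^j$ is invariant under $B^{(k)}$. Each $\pi_J\L^j$ is dense in the $j$th copy of $\H$. So $\dim\L''=|J|\ge\dim\L$, and $\L=\L''$.
\end{proof}

If $\AA$ is $2$-fold transitive, the closed operators in question are scalars, and we recover Theorem 3.1 of~\cite{FHR}.

\subsection{The case of finite multiplicity}

In this subsection $\Omega$ is a probability space, $k$ is finite, and $\AA$ is a transitive algebra on $\H=L^2(\Omega;\cc^k)$ containing $L^\infty(\Omega)$.

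\begin{Lemma}\label{local}
Let $1\le m\le\infty$ and let $\L\in\Lat\AA^{(m)}$ have fibers $L_x$. For all $x,y$ outside one null set, there is a nonzero $A\in M_k(\cc)$ with $A^{(m)}L_x\subseteq L_y$.
\end{Lemma}
\begin{proof}
The projections on a separable Hilbert space form a second countable space in the strong topology. After deleting a null set, we may therefore assume that every strong neighborhood of every $\Pi(x)$ has inverse image of positive measure under $\Pi$.

Suppose that the assertion fails for $x,y$. Then there are finitely many unit vectors $\xi_j\in L_x$ and $\eta_j\in L_y^\perp$ such that the functionals $\rho_j(A)=\langle A^{(m)}\xi_j,\eta_j\rangle$ span the dual of $M_k(\cc)$. So there is a constant $C$ with
\[
\|T\|\le C\max_j\|(\mathrm{id}\otimes\rho_j)(T)\|\qquad\big(T\in\B(L^2(\Omega))\otimes M_k(\cc)\big).
\]
Take $0<\eps<1/(2C)$. The sets
\[
\Omega_0=\{z:\max_j\|\Pi(z)\xi_j-\xi_j\|<\eps\},\qquad\Omega_1=\{z:\max_j\|\Pi(z)\eta_j\|<\eps\}
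\]
have positive measure. Let $T\in\chi_{\Omega_1}\AA\chi_{\Omega_0}\subseteq\AA$, and let $f\in L^2(\Omega_0)$ and $g\in L^2(\Omega_1)$ be unit vectors. Then $f\otimes\xi_j$ is within $\eps$ of $\L$, and $g\otimes\eta_j$ is within $\eps$ of $\L^\perp$. Hence
\[
|\langle(\mathrm{id}\otimes\rho_j)(T)f,g\rangle|=|\langle T^{(m)}(f\otimes\xi_j),g\otimes\eta_j\rangle|\le2\eps\|T\|.
\]
It follows that $\|T\|\le2C\eps\|T\|$, so $T=0$. But $\chi_{\Omega_1}\AA\chi_{\Omega_0}\ne0$ by transitivity.
\end{proof}

\begin{Proposition}\label{typeI}
$\AA$ is ultraweakly dense in $\B(\H)$.
\end{Proposition}
\begin{proof}
Strong density is the theorem of Douglas and Pearcy~\cite{D-P}. It can be recovered as follows. The fibers of the graph of a closed densely defined operator $S$ commuting with $\AA$ are graphs of matrices $S(y)$. By Lemma~\ref{local}, any two of these matrices, outside a null set, have a common eigenvalue. So some $\lambda$ is an eigenvalue of $S(y)$ on a set of positive measure. The invariant subspace $\ker(S-\lambda I)$ is then nonzero, so $S=\lambda I$. Now apply Proposition~\ref{bicomm}.

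Let $\L\in\Lat\AA^{(\infty)}$. We must show that $\L$ is trivial. Let $W$ be the largest subspace of $\ell^2$ with $\H\otimes W\subseteq\L$. Replacing $\L$ by $\L\cap(\H\otimes W^\perp)$, we may assume that $W=0$, and must prove that $\L=0$. For each finite dimensional $V\subseteq\ell^2$, the subspace $\L\cap(\H\otimes V)$ is trivial by strong density, and hence zero.

Suppose that $\L\ne0$. By transitivity, the coordinates of its vectors have dense span in $\H$. So for almost every $x$ the coordinates of the vectors of $L_x$ span $\cc^k$. Fix such an $x$, outside the null set of Lemma~\ref{local}. Every vector of $\cc^k\otimes\ell^2$ is a tensor of finite rank. Thus there is a finite dimensional $V$ such that the coordinates of $L_x\cap(\cc^k\otimes V)$ already span $\cc^k$. For almost every $y$ we have $L_y\cap(\cc^k\otimes V)=0$. For such $y$, a matrix $A$ with $A^{(\infty)}L_x\subseteq L_y$ annihilates all these coordinates, and so $A=0$. This contradicts Lemma~\ref{local}.
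\end{proof}

\subsection{The general case}

We quote the following result.

\begin{Theorem}[OpenAI~\cite{O1}]\label{quoted}
The hyperfinite type $II_1$ factor $\R$ contains a nonzero quasinilpotent operator $T$ such that $0$ and $I$ are the only projections $p\in\R$ with $(I-p)Tp=0$.
\end{Theorem}

\begin{proof}[Proof of Theorem~\ref{class}]
1. Let $z\neq0$ be a central projection such that $\M z$ is of type $I_k$, with $k$ finite. Choose a nonzero abelian projection $e\in\M'z$. The algebra $e\M'e$ is abelian, and its commutant $\M e$ is of type $I_k$. So $e\M'e$ is unitarily equivalent to $L^\infty(\Omega)$ acting on $L^2(\Omega;\cc^k)$. If $\AA\supseteq\M'$ is transitive, then $e\AA e$ is ultraweakly dense by Proposition~\ref{typeI}. By Lemma~\ref{corner}, so is $\AA$.

\smallskip
2. Let $z\ne0$ be a central projection such that $\M z$ is finite. If $\AA\supseteq\M'$ is $2$-fold transitive, then so is $z\AA z$, and $z\AA z$ contains $(\M z)'$. By Proposition~\ref{bicomm} and Lemma~\ref{corner}, $\AA$ is strongly dense. Thus $\Delta(\M)\subseteq\{1,\infty\}$.

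Every type $II_1$ von Neumann algebra contains a unital copy of $\R$. So does every properly infinite one, since it contains a unital copy of $\B(\ell^2)$. Embedding diagonally, we may assume that $\R\subseteq\M$, and then $\M'\subseteq\R'$. Theorem~\ref{hyper} gives $\infty\in\Delta(\M)$. Let $T\in\R$ be as in Theorem~\ref{quoted}. The algebra $\{T\}'$ contains $\R'$ and $T$. The projection onto any of its invariant subspaces lies in $\R$, and is therefore $0$ or $I$. So $\{T\}'$ is transitive. It is not $2$-fold transitive, because the graph of the nonscalar operator $T$ is a nontrivial member of $\Lat(\{T\}')^{(2)}$. Hence $1\in\Delta(\M)$.

\smallskip
3. We can write $\H=\G\otimes\ell^2$ with $I\otimes\B(\ell^2)\subseteq\M$. Then $\M'\subseteq\B(\G)\otimes I$. Given $1\le n\le\infty$, let $\AA$ be the algebra of Theorem~\ref{main} with $m=n+1$ (so $m=\infty$ if $n=\infty$). The algebra $\B(\G)\otimes\AA$ contains $\M'$. By Lemma~\ref{tensor} and Proposition~\ref{dense}, it has degree $n$ and is not ultraweakly dense.
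\end{proof}

\end{document}
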